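\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\M{\mathcal M}
\def\J{\mathcal J}
\def\N{\mathcal N}
\def\dist{\operatorname{dist}}
\def\eps{\varepsilon}

\title[Uniform estimates with several modulation symmetries]{Uniform estimates on multilinear singular integrals with several modulation symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound multilinear multipliers that are singular along a subspace, uniformly under independent dilations of the frequency variables (Theorem \ref{main}). This yields uniform estimates in the whole open Banach range for $n$-linear forms with a $k$-parameter modulation symmetry, for every $k<n/2$.
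\end{abstract}

\maketitle

\section{Introduction}\label{intro-sec}

This article establishes a uniform version of the theorem of Muscalu, Tao and Thiele \cite{mtt-1} on multipliers singular along a subspace. Their paraproduct estimates \cite{mtt-2} were designed as a step towards such a version, which they obtained in \cite{mtt-3} for a singular line and exponents greater than $2$. We treat singular subspaces of every dimension allowed in \cite{mtt-1}, and all exponents in the open Banach range.

To describe the problem, let $K$ be a Calder\'on--Zygmund kernel on $\R^d$, let $v_1,\dots,v_n$ be nonzero vectors spanning $\R^d$, and consider
\begin{equation}\label{kernel}
T(f_1,\dots,f_n)(x)=\operatorname{p.v.}\int_{\R^d}\prod_{j=1}^n f_j(x-v_j\cdot t)\,K(t)\,dt .
\end{equation}
Its symbol is $\widehat K(\sum_j\xi_jv_j)$. If $n=d$, this is a Coifman--Meyer operator \cite{cm}, and it splits into paraproducts. Changing the lengths $|v_j|$ shifts the scales of the factors in these paraproducts against each other, and by \cite{mtt-2} such shifts do not affect the bounds. If $n>d$, the symbol is singular along a subspace of dimension $k=n-d$, and $|T|$ is unchanged by a $k$-parameter group of modulations. The bounds of \cite{mtt-1} then deteriorate when the lengths $|v_j|$ cease to be comparable. We shall see that they need not.

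\begin{definition}\label{adm-def}
Let $L\subset\R^n$ be a subspace of dimension $k<n$, and let $0<\delta<1$. A set $G$ of $k$ indices is a \emph{$\delta$-basis} if
\[
\max_{1\le i\le n}|\zeta_i|\le\delta^{-1}\max_{j\in G}|\zeta_j|\qquad\text{for all }\zeta\in L .
\]
We call $L$ \emph{$\delta$-admissible} for exponents $1<p_1,\dots,p_n<\infty$ if there is a random $\delta$-basis $G$ with
\begin{equation}\label{adm}
\mathbb P(j\in G)\le\min(1/2,\,1/p_j')-\delta\qquad\text{for }1\le j\le n .
\end{equation}
A function $m$ on $\R^n\setminus L$ is a \emph{symbol singular along $L$} if
\[
|\partial^\alpha m(\zeta)|\le\dist(\zeta,L)^{-|\alpha|}
\]
for all $|\alpha|\le N$, where $N$ is a large integer. It is \emph{invariant} if $m(\zeta+s)=m(\zeta)$ for all $s\in L$.
\end{definition}

Given nonzero real numbers $\lambda_1,\dots,\lambda_n$ and Schwartz functions $f_j$ on $\R$, put
\[
T_m(x)=\int_{\R^n}m\Big(\frac{\xi_1}{\lambda_1},\dots,\frac{\xi_n}{\lambda_n}\Big)\prod_{j=1}^n\widehat f_j(\xi_j)e^{2\pi ix\xi_j}\,d\xi .
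\]
Fix a smooth even function $\phi$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $l\in\Z$ let
\[
m_l(\zeta)=m(\zeta)\big(\phi(2^{-l}\dist(\zeta,L))-\phi(2^{1-l}\dist(\zeta,L))\big),
\qquad
T_m^*=\sup_{l_0\le l_1}\Big|\sum_{l=l_0}^{l_1}T_{m_l}\Big| .
\]
By dominated convergence $|T_m|\le T_m^*$.

\begin{theorem}\label{main}
Let $n\ge2$, $1<p_j<\infty$ and $1/p=\sum_j1/p_j$. Let $L$ be $\delta$-admissible for these exponents, and let $m$ be a symbol singular along $L$. Assume one of the following.
\begin{itemize}
\item[(a)] The symbol $m$ is invariant.
\item[(b)] There is a $\delta$-basis $G_0$ with $|\lambda_j|\le\delta^{-1}\min_i|\lambda_i|$ for all $j\in G_0$.
\end{itemize}
Then
\begin{equation}\label{main-est}
\|T_m^*\|_p\le C\prod_{j=1}^n\|f_j\|_{p_j}.
\end{equation}
Here $C$ and $N$ depend only on $n$, $\delta$ and the $p_j$. In particular they do not depend on the $\lambda_j$.
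\end{theorem}

The exponent $p$ may be less than $1$. For the operators \eqref{kernel} the theorem reads as follows.

\begin{corollary}\label{kernel-cor}
Let $n\ge\max(d,2)$, and suppose that any $d$ of the unit vectors $v_j/|v_j|$ have determinant at least $\delta_0>0$ in absolute value. Suppose that $|\partial^\alpha\widehat K(\tau)|\le|\tau|^{-|\alpha|}$ for sufficiently many $\alpha$. If $1<p_j<\infty$ and
\[
\sum_{j=1}^n\max(1/2,\,1/p_j)<d ,
\]
then \eqref{kernel} maps $L^{p_1}\times\dots\times L^{p_n}$ to $L^p$, where $1/p=\sum_j1/p_j$. The bound depends only on $n$, $\delta_0$ and the $p_j$, and not on the lengths $|v_j|$.
\end{corollary}

We now turn to the forms of \cite{mtt-1}. Let $\Gamma=\{\xi\in\R^n:\sum_j\xi_j=0\}$. A $k$-dimensional subspace of $\R^n$ is \emph{nondegenerate} if it is a graph over every set of $k$ coordinates. We call it \emph{balanced} if the orthogonal projection onto it has all diagonal entries equal to $k/n$. Every nondegenerate subspace becomes balanced after a dilation of the coordinates, and this dilation tells us which symbols to attach to it.

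\begin{corollary}\label{form-cor}
Let $1\le k<n/2$, and let $\Gamma'\subset\Gamma$ be a nondegenerate subspace of dimension $k$. Then there are nonzero $\lambda_j$ such that
\[
L=\{\zeta\in\R^n:(\lambda_1\zeta_1,\dots,\lambda_n\zeta_n)\in\Gamma'\}
\]
is balanced. Fix any such $\lambda_j$, and let $m$ be a symbol singular along $L$. If $k\ge2$, assume that $m$ is invariant. Then
\begin{equation}\label{form-est}
\Big|\int_\Gamma m\Big(\frac{\xi_1}{\lambda_1},\dots,\frac{\xi_n}{\lambda_n}\Big)\prod_{j=1}^n\widehat f_j(\xi_j)\,d\xi_1\cdots d\xi_{n-1}\Big|\le C\prod_{j=1}^n\|f_j\|_{p_j}
\end{equation}
whenever $1<p_j<\infty$ and $\sum_j1/p_j=1$. The constant $C$ depends only on $n$ and the $p_j$, and not on $\Gamma'$.
\end{corollary}

Invariance says precisely that the form has a $k$-parameter modulation symmetry. It is not required in \cite{mtt-1} or \cite{mtt-3}, but for uniform bounds in higher rank it cannot be omitted.

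\begin{proposition}\label{counter}
Let $2\le k<n/2$. For no exponents as in Corollary \ref{form-cor} does \eqref{form-est} hold with a constant independent of $\Gamma'$ for all symbols singular along $L$.
\end{proposition}

Let us place these results among the known ones. For $n=3$ and $k=1$, Corollary \ref{form-cor} covers the bilinear Hilbert transforms of Lacey and Thiele \cite{lt}. Uniform bounds for them were proved in increasing ranges by Thiele \cite{thiele}, Grafakos and Li \cite{gl}, Li \cite{li}, and Uraltsev and Warchalski \cite{uw}. The last of these papers reaches the whole open Banach range, as well as further exponents that Corollary \ref{form-cor} does not address. Fraccaroli, Saari and Thiele \cite{fst} treat trilinear forms on functions of several variables.

For $k=1$ and general $n$, the line $\Gamma'$ is spanned by $(\lambda_1,\dots,\lambda_n)$, and our symbols are those of \cite{mtt-3}. There \eqref{form-est} is proved for $2<p_j<\infty$. As far as we know, the full range is new for all $n\ge4$, and no uniform estimate of this kind was known for $k\ge2$.

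The restriction $k<n/2$ is the one in \cite{mtt-1}, and our method says nothing beyond it. The first excluded case, $n=4$ and $k=2$, contains the trilinear Hilbert transform. A bound for that operator with fixed slopes was recently obtained in \cite{openai}.

Our proof is pointwise in $x$. It rests on two published results: the variation norm Carleson theorem of Oberlin, Seeger, Tao, Thiele and Wright \cite{osttw}, and the maximal paraproduct estimate of \cite{mtt-2}. The first shows that at a given point $x$ each $f_j$ has few large frequencies. This count is invariant under dilations, so the $\lambda_j$ never enter it. The count organizes $T_m(x)$ into a sequence of paraproducts, each centered at a frequency $s\in L$ that depends on $x$. To control all of these at once, we show that the modulations of $f_j$ are imitated at $x$ by a list of functions of polynomial length that does not depend on $x$. The estimate of \cite{mtt-2} in $L^q$, with $q$ large, then allows a union bound over the list.

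Several ingredients have a history. The selection of frequencies in Section \ref{function-sec} goes back to Carleson \cite{carleson}, and the functions in the list are phase plane projections as in \cite{thiele, mtt-3}. The pointwise use of variation norms is in the spirit of Young's integral \cite{young}; compare \cite{osttw, dmt}. Proposition \ref{counter} uses the mechanism behind the failure of maximal Mikhlin multiplier theorems \cite{cghs}.

Theorem \ref{main} is proved in Sections \ref{notation-sec}--\ref{many-sec}. The corollaries are deduced in Section \ref{cor-sec}, and Proposition \ref{counter} is proved in Section \ref{counter-sec}.

\section{Notation and preliminaries}\label{notation-sec}

We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $n$, $\delta$ and the exponents. The Hardy--Littlewood maximal operator is $\M$, and $\varphi(D)$ is the Fourier multiplier with symbol $\varphi$. For $t\in\Z$ put
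\[
P_t=\phi(2^{-t}D),\qquad\Delta_t=P_t-P_{t-1},\qquad\omega(\xi,t)=[\xi-2^t,\xi+2^t].
\]
A \emph{bump} adapted to a compact interval $\omega$ is a function $\varphi$ supported in $\omega$ with $|\varphi^{(\alpha)}|\le|\omega|^{-\alpha}$ for $0\le\alpha\le N_0$. For a \emph{weak bump} we require this only for $\alpha\le2$. We take $N_0\ge10$ large enough for Theorem \ref{mtt} below, and $N$ much larger than $N_0$. The Littlewood--Paley and Fefferman--Stein inequalities will be used freely; see \cite{stein}.

For a Schwartz function $f$ let
\[
V_rf(x)=\sup_{\xi_0<\xi_1<\dots<\xi_u}\Big(\sum_{\nu=1}^u\Big|\int_{\xi_{\nu-1}}^{\xi_\nu}\widehat f(\xi)e^{2\pi ix\xi}\,d\xi\Big|^r\Big)^{1/r}.
\]

\begin{theorem}[{\cite[Theorem 1.2]{osttw}}]\label{carleson}
If $1<p<\infty$ and $r>\max(2,p')$, then $\|V_rf\|_p\le C_{p,r}\|f\|_p$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{mtt-2}}]\label{mtt}
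Let $1\le u<q<\infty$, where $u$ is an integer, and let $A_2,\dots,A_u\in\Z$. For each $l\in\Z$ let $\psi_l$ be a bump adapted to $[-2^l,2^l]$ that vanishes at the origin. Then
\[
\Big\|\sup_{l_0\le l_1}\Big|\sum_{l=l_0}^{l_1}\psi_l(D)h_1\prod_{i=2}^uP_{l+A_i}h_i\Big|\Big\|_{q/u}\le C_{u,q}\prod_{i=1}^u\|h_i\|_q ,
\]
with a constant independent of the $A_i$.
\end{theorem}

This is the maximal estimate of \cite{mtt-2} for the polytope given by $j_1\le j_{u+1}$ and $j_i\le j_1+A_i$, after writing $P_t=\sum_{t'\le t}\Delta_{t'}$.

\begin{definition}
The \emph{size} of $f$ at $x$ on a compact interval $\omega$ is
\[
S_f(x,\omega)=\sup_\varphi|\varphi(D)f(x)| ,
\]
where $\varphi$ runs over all weak bumps adapted to subintervals of $\omega$.
\end{definition}

Size is increasing in $\omega$ and is at most $|\omega|\,\|\widehat f\|_\infty$. It has two further properties:
\begin{gather}
S_f(y,\omega)\lesssim(1+|\omega||x-y|)^2S_f(x,\omega),\label{slow}\\
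\sum_\nu S_f(x,\omega_\nu)^r\le V_rf(x)^r\quad\text{for pairwise disjoint }\omega_\nu .\label{count}
\end{gather}
For \eqref{slow}, multiply a weak bump adapted to $\omega'\subset\omega$ by $e^{2\pi i(y-x)\xi}$. The result is $O((1+|\omega'||x-y|)^2)$ times a weak bump. For \eqref{count}, integrate by parts. Since $\|\varphi'\|_1\le1$, the size $S_f(x,\omega)$ is at most the oscillation on $\omega$ of the partial Fourier integrals of $f$ at $x$.

We now normalize the setting of Theorem \ref{main}. Write $\lambda_j=c_j2^{M_j}$ with $M_j\in\Z$ and $1\le|c_j|<2$, and absorb the $c_j$ into $L$ and the $m_l$. After halving $\delta$ we may thus assume that $\lambda_j=2^{M_j}$, that $|\partial^\alpha m_l|\lesssim2^{-l|\alpha|}$, and that $m_l$ is supported where the Euclidean distance to $L$ lies in $[2^{l-1},2^{l+2}]$. If $k=0$, then (a) holds automatically, so in case (b) we assume $k\ge1$.

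From here to the end of Section \ref{many-sec}, distances in $\R^n$ are measured in the maximum norm. Put
\[
C_1=1+2/\delta,\qquad R=8C_1 .
\]
Fix an integer $a$ with $2^a\ge6R$, and let $b=a+5$. An \emph{annular bump at scale $t$} is a function $\psi$ supported in $\{2^{t-a}\le|\xi|\le2^{t+a}\}$ with $|\psi^{(\alpha)}|\le2^{-t\alpha}$ for $\alpha\le N_0$. We write $\Psi_t$ for the set of these. A \emph{level} is a number $\rho\in\{1,\frac12,\frac14,\dots\}$.

By \eqref{adm}, every index $j$ is omitted by some $\delta$-basis. For $s\in L$ and $y\in\R$ this gives $|s|\le\delta^{-1}|s-ye_j|$, and hence $|y|\le(1+\delta^{-1})\dist(ye_j,L)$. Consequently
\begin{equation}\label{axis}
m_l(s+ye_j)=0\quad\text{unless}\quad2^{l-1}\le|y|\le(R-1)2^l\qquad(s\in L).
\end{equation}
Define $r_j$ by $1/r_j=\min(1/2,1/p_j')-\delta/2$. Then $r_j>\max(2,p_j')$, and \eqref{adm} gives
\begin{equation}\label{theta}
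r_j\,\mathbb P(j\in G)\le1-\delta .
\end{equation}

Theorem \ref{main} will follow from a pointwise bound.

\begin{proposition}\label{pointwise}
Let the $f_j$ be Schwartz functions with compactly supported Fourier transforms and $\|f_j\|_{p_j}\le1$, and let $l_*\in\Z$. There is a set $E$ with $|E|\lesssim1$ such that
\[
\Big|\sum_{l=l_0}^{l_1}T_{m_l}(x)\Big|\lesssim1\qquad\text{for all }x\notin E\text{ and }l_0\le l_1\le l_* .
\]
\end{proposition}

Indeed, replacing every $f_j$ by $2^{t/p_j}f_j(2^t\cdot)$ and every $M_j$ by $M_j+t$ preserves the hypotheses. So the proposition gives \eqref{main-est} for such $f_j$, with $L^{p,\infty}$ in place of $L^p$.

To pass to the strong estimate, restrict to $|l|\le l_*$, replace $f_j$ by $P_{l_*}f_j$, and linearize the supremum. The resulting multilinear operator is given by rapidly decaying kernels, so the weak estimate extends to all $f_j\in L^{p_j}$. The subspace $L$ is $\delta/2$-admissible for all nearby exponents. Multilinear Marcinkiewicz interpolation \cite{janson, gk} therefore gives the strong estimate, uniformly in $l_*$. Letting $l_*\to\infty$ and using Fatou's lemma proves \eqref{main-est}.

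We now fix $f_j$ and $l_*$ as in Proposition \ref{pointwise}. For $y\in\R$, $\zeta\in\R^n$ and $\tau>0$, and with $x$ understood, write
\[
S_j(y,\tau)=S_{f_j}\big(x,2^{M_j}[y-\tau,y+\tau]\big),\qquad S(\zeta,\tau)=\prod_{j=1}^nS_j(\zeta_j,\tau).
\]
Choose a smooth $\vartheta$ supported in $[-1,1]$ whose integer translates sum to $1$. Split $m_l=\sum_{z\in2^l\Z^n}m_{l,z}$, where
\[
m_{l,z}(\zeta)=m_l(\zeta)\prod_j\vartheta\big(2^{-l}(\zeta_j-z_j)\big).
\]

Suppose that $\Sigma$ is supported in $\{|\zeta-z|\le\gamma2^l\}$ with $1\le\gamma\le3R$, and that $|\partial^\alpha\Sigma|\lesssim2^{-l|\alpha|}$ for $|\alpha|\le N$. A Fourier series on the doubled cube gives
\begin{equation}\label{tensor}
\Sigma(\zeta)=\sum_\nu c_\nu\prod_j\varphi_{\nu,j}(\zeta_j-z_j),\qquad\sum_\nu|c_\nu|\lesssim1 ,
\end{equation}
with bumps $\varphi_{\nu,j}$ adapted to $[-2\gamma2^l,2\gamma2^l]$. In particular, if $m_{l,z}\ne0$, then
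\begin{equation}\label{cube}
\dist(z,L)\le2^{l+3}\qquad\text{and}\qquad|T_{m_{l,z}}(x)|\lesssim S(z,2^{l+3}).
\end{equation}

\section{The case of one function}\label{function-sec}

The next lemma supplies the list of functions mentioned in the introduction. What matters is that $h_\beta$ depends neither on $x$ nor on $\xi$.

\begin{lemma}\label{model}
Let $1<p<\infty$ and $r>\max(2,p')$. Let $f$ be a Schwartz function with $\|f\|_p\le1$, let $t_*\in\Z$, and let $\rho$ be a level. There are $O(\rho^{-r})$ indices $\beta$, and for each of them a Schwartz function $h_\beta$, a function $H_\beta$, and a family $\J_\beta$ of disjoint dyadic intervals $J$ carrying frequencies $\xi_J$, with the following properties.
\begin{itemize}
\item[(i)] We have $\sum_{J\in\J_\beta}|J|\lesssim\rho^{-p}$, and $\|H_\beta\|_q\lesssim_q\rho^{1-p/q}$ for all $1<q<\infty$.
\item[(ii)] We have
\[
H_\beta\ge\rho1_{\bigcup\J_\beta}+\M h_\beta+\Big(\sum_t\sup_{\psi\in\Psi_t}|\psi(D)h_\beta|^2\Big)^{1/2}.
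\]
\item[(iii)] Suppose that $V_rf(x)\le1$, that $\xi\in\R$ and $t_0\le t_1\le t_*$, and that
\[
\rho/2<S_f(x,\omega(\xi,t+b))\le\rho\qquad\text{for }t_0\le t\le t_1 .
\]
Then there are $\beta$ and $J\in\J_\beta$ with $x\in J$, $|J|\ge2^{-t_0}$ and $|\xi-\xi_J|\le2^{t_0+b+1}$, such that
\begin{equation}\label{imitate}
\sum_{t=t_0}^{t_1}\sup_{\psi\in\Psi_t}\big|\psi(D-\xi)f(x)-e^{2\pi i\xi_Jx}\psi(D)h_\beta(x)\big|\lesssim H_\beta(x).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Throughout we use only scales $t\le t_*+a+2$ and dyadic intervals of the corresponding lengths $2^{-t}$.

\medskip\noindent\textbf{Step 1: selection of frequencies.}
Let $I$ be dyadic with $|I|=2^{-t}$. Call $\xi$ \emph{heavy} for $I$ if $S_f(y,\omega(\xi,t+b))>\rho/2$ for some $y\in I$. By \eqref{slow} this size is then $\gtrsim\rho$ for all $y\in I$. Sufficiently long intervals have no heavy frequencies.

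We attach to each $I$ an ordered list of disjoint frequency intervals. The list is empty for sufficiently long $I$. Otherwise we start from the list of the parent of $I$, and for as long as possible we append intervals $\omega(\xi,t+b)$, with $\xi$ heavy for $I$, that are disjoint from those already listed. For $y\in I$, every listed interval has size $\gtrsim\rho$ at $y$. By \eqref{count} the list therefore has at most $C_0(V_rf(y)/\rho)^r$ entries, for a constant $C_0$. In particular the procedure stops.

For $1\le\beta\le C_0\rho^{-r}$ let $\J_\beta$ consist of the maximal dyadic intervals $J$ whose list has at least $\beta$ entries. Let $\xi_J$ be the center of the $\beta$-th entry, and write $|J|=2^{-t_J}$. On $J$ we have $V_rf\gtrsim\rho$. Hence $\sum_{J\in\J_\beta}|J|\lesssim\rho^{-p}$ by Theorem \ref{carleson}, and $\J_\beta$ is finite.

\medskip\noindent\textbf{Step 2: construction of $h_\beta$.}
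Fix $\beta$. For $J\in\J_\beta$ put $g_J(y)=e^{-2\pi i\xi_Jy}f(y)$. For $t\ge t_J$, let $E_{J,t}$ be the union of the dyadic $I\subset J$ of length $2^{-t}$ that contain a point $y$ with $S_f(y,\omega(\xi_J,t+1))\le\rho$. These sets decrease as $t$ increases. For $t<t_J$ we take $E_{J,t}$ to be empty. If $E_{J,t}$ is nonempty, then \eqref{slow} gives
\begin{equation}\label{growth}
|P_{t'}g_J(y)|\lesssim\rho\,\big(1+2^t\dist(y,E_{J,t})\big)^2\qquad\text{for all }t'\le t\text{ and }y\in\R .
\end{equation}

Let $\chi$ be a Schwartz function with integral $1$ and Fourier support in $[-\frac18,\frac18]$. Let $w_{J,t}$ be the convolution of $1_{E_{J,t}}$ with $2^t\chi(2^t\cdot)$, and define
\[
h_\beta=\sum_{J\in\J_\beta}\sum_tw_{J,t}\,\Delta_tg_J .
\]
The terms with index $t$ have Fourier support in $\{2^{t-2}\le|\xi|\le2^{t+2}\}$. Put
\[
B_{J,t}(y)=\sum_{y'\in\partial E_{J,t}}(1+2^t|y-y'|)^{-2},\qquad B_t=\sum_JB_{J,t},\qquad B=\sum_tB_t .
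\]
From \eqref{growth} and the decay of $\chi$ we get
\begin{equation}\label{edge}
|(w_{J,t}-1_{E_{J,t}})\Delta_tg_J|\lesssim\rho B_{J,t}.
\end{equation}
The sum $\sum_t1_{E_{J,t}}\Delta_tg_J$ telescopes at each point, and so by \eqref{growth} it is $O(\rho1_J)$. Therefore
\[
|h_\beta|\lesssim\rho\,(1_{\bigcup\J_\beta}+B).
\]

We claim that $\|B\|_q\lesssim\rho^{-p/q}$. Each $y'\in\partial E_{J,t}$ is an endpoint of a dyadic interval of length $2^{-t}$ that is disjoint from $E_{J,t}$. Let $F(J,t,y')\subset3J$ be the half of that interval farther from $y'$.

For fixed $J$, the halves lying to the right of their points $y'$ are pairwise disjoint. To see this, suppose that two of them meet, belonging to $(t,y')$ and $(\tilde t,\tilde y')$ with $\tilde t\ge t$. Then $\tilde y'\in[y',y'+2^{-t})$, and the points just to the left of $\tilde y'$ lie in $E_{J,\tilde t}\subset E_{J,t}$. This forces $\tilde y'=y'$, and then $\tilde t=t$. The same holds on the left.

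We have $(1+2^t|\cdot-y'|)^{-2}\lesssim(\M1_{F(J,t,y')})^2$ and $1_{3J}\lesssim(\M1_J)^2$. Two applications of the Fefferman--Stein inequality now give
\begin{equation}\label{triple}
\|B\|_q\lesssim\Big\|\sum_J1_{3J}\Big\|_q\lesssim\Big(\sum_J|J|\Big)^{1/q}\lesssim\rho^{-p/q},
\end{equation}
as claimed.

Define $H_\beta$ to be $\rho B$ plus the right-hand side of (ii). For $\psi\in\Psi_t$ we have $|\psi(D)h|\lesssim\sum_{|t'-t|\le a+1}\M\Delta_{t'}h$. So the square function in (ii) is bounded on $L^q$, and (i) follows.

\medskip\noindent\textbf{Step 3: proof of (iii).}
The frequency $\xi$ is heavy for the dyadic interval $I\ni x$ of length $2^{-t_0}$. Hence $\omega(\xi,t_0+b)$ meets some entry of the list of $I$, say the $\beta$-th. Since $V_rf(x)\le1$, we have $\beta\le C_0\rho^{-r}$. Let $J\in\J_\beta$ be the interval containing $I$. Then $t_J\le t_0$ and $|\xi-\xi_J|\le2^{t_0+b+1}$.

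Each of the terms of \eqref{imitate} with $t<t_0+b$ is $O(\rho+\M h_\beta(x))$, which is acceptable. Now let $t_0+b\le t\le t_1$ and $\psi\in\Psi_t$. The function $\psi(\cdot-\xi)-\psi(\cdot-\xi_J)$ is $O(2^{t_0-t})$ times a weak bump adapted to $\omega(\xi,t+b)$. Thus
\begin{equation}\label{shift}
\big|\psi(D-\xi)f(x)-e^{2\pi i\xi_Jx}\psi(D)g_J(x)\big|\lesssim2^{t_0-t}\rho .
\end{equation}
By the Fourier supports,
\[
\psi(D)(h_\beta-g_J)=\sum_{|t'-t|\le a+2}\psi(D)\Big((w_{J,t'}-1)\Delta_{t'}g_J+\sum_{J'\ne J}w_{J',t'}\Delta_{t'}g_{J'}\Big).
\]
For these $t'$ we have $t'\ge t_J$ and $\omega(\xi_J,t'+1)\subset\omega(\xi,t+b)$, so that $x\in E_{J,t'}$. The sets $E_{J',t'}$ are pairwise disjoint. By \eqref{growth} and \eqref{edge}, the function in parentheses is bounded at $y$ by a constant times
\[
\rho B_{t'}(y)+\rho\,1_{\R\setminus E_{J,t'}}(y)\,(1+2^t|x-y|)^2 .
\]
The kernel of $\psi(D)$ is $O(2^t(1+2^t|y|)^{-10})$, and $B_{t'}(y)\lesssim(1+2^t|x-y|)^2B_{t'}(x)$. So the first term contributes $O(\rho B_{t'}(x))$. The second contributes $O(\rho(1+2^t\dist(x,\partial E_{J,t'}))^{-7})$, which is no larger. Hence
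\[
|\psi(D)(h_\beta-g_J)(x)|\lesssim\rho\sum_{|t'-t|\le a+2}B_{t'}(x).
\]
Summing this and \eqref{shift} over $t$ proves \eqref{imitate}.
\end{proof}

\section{The case of one frequency}\label{one-sec}

We next estimate the part of $T_m$ that lies near a single point $s\in L$. The exceptional set must not depend on $s$.

\begin{proposition}\label{chain}
There is a set $E$ with $|E|\lesssim1$ such that the following holds for $x\notin E$. We have $V_{r_j}f_j(x)\le1$ for all $j$. Moreover, for all $s\in L$, $R\le R'\le2R$ and $l_0\le l_1\le l_*$,
\begin{equation}\label{chain-est}
\Big|\sum_{l=l_0}^{l_1}\ \sum_{z\in2^l\Z^n,\ |z-s|\le R'2^l}T_{m_{l,z}}(x)\Big|\lesssim S(s,2^{l_1+b})^{1-\delta/2}.
\end{equation}
\end{proposition}

\begin{proof}
Put $\eps=\delta/4$, and fix $q>n$ with $\eps q/n>p_j+r_j+1$ for all $j$. For each $j$ and each level $\rho$, apply Lemma \ref{model} to $f_j$ with the exponents $p_j,r_j$ and with $t_*=l_*+M_j$. For $s\in L$ define
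\[
\psi^s_{j,l}(\xi)=m_l(s+2^{-M_j}\xi e_j).
\]
By \eqref{axis} this is $O(1)$ times an element of $\Psi_{l+M_j}$. In case (a) it does not depend on $s$. In case (b), for $s,s'\in L$, the difference $\psi^s_{j,l}-\psi^{s'}_{j,l}$ is $O(2^{-l}|s-s'|)$ times such an element.

\medskip\noindent\textbf{Step 1: the exceptional set.}
We put into $E$ the sets $\{V_{r_j}f_j>1\}$. We also put into $E$ the sets $\{H_\beta>\rho^{1-\eps}\}$, for all $j$, $\rho$ and $\beta$. For given $j$ and $\rho$ there are $O(\rho^{-r_j})$ of the latter, each of measure $O(\rho^{\eps q-p_j})$. So the total measure is $O(1)$.

Next choose for every $i$ a level $\rho_i$ and one of the indices $\beta_i$ belonging to $f_i$ and $\rho_i$. Write $h_i,H_i,\J_i$ for the corresponding objects. Choose also an index $j$ and a set $A$ of indices not containing $j$. Put $u=|A|+1$ and
\[
Y_l^s=\psi^s_{j,l}(D)h_j\prod_{i\in A}P_{l+M_i}h_i .
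\]
To these data we associate a function $Z$ satisfying
\begin{equation}\label{Z}
\int Z^{q/u}\lesssim\prod_{i\in A\cup\{j\}}\rho_i^{q/u}\ \prod_{i=1}^n\rho_i^{-p_i}.
\end{equation}

In case (a) let $Z=\sup_{l_0\le l_1}|\sum_{l=l_0}^{l_1}Y_l^0|$. Then \eqref{Z} follows from Theorem \ref{mtt} and Lemma \ref{model}.

In case (b) let $\J$ be the family of nonempty intersections $J=\bigcap_{i\in G_0}J_i$ with $J_i\in\J_i$. These are disjoint dyadic intervals. Let $s(J)$ be the point of $L$ with $2^{M_i}s(J)_i=\xi_{J_i}$ for $i\in G_0$. Put $M=\max_{i\in G_0}M_i$, so that $2^M\lesssim2^{M_i}$ for every $i$. For $x\in J\in\J$ let
\[
Z(x)=\sup\Big\{\Big|\sum_{l=l_0}^{l_1}Y_l^{s(J)}(x)\Big|:\ l_0\le l_1,\ 2^{l_0+M}|J|\ge1\Big\},
\]
and let $Z=0$ elsewhere.

Replacing $h_i$ by $h_i1_{3J}$ changes its factor in $Y_l^{s(J)}(x)$ by $O((2^{l+M}|J|)^{-1}\M h_i(x))$. Each factor is $O(\M h_i(x))$. So making all these replacements changes $Z(x)$ by $O(\prod_{A\cup\{j\}}\M h_i(x))$. We apply Theorem \ref{mtt} for each $J$ and sum over $J$ by H\"older's inequality. This gives
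\[
\int Z^{q/u}\lesssim\prod_{i\in A\cup\{j\}}\Big(\|h_i\|_q^q+\int|h_i|^q\sum_{J\in\J}1_{3J}\Big)^{1/u}.
\]
As in \eqref{triple}, $\|\sum_J1_{3J}\|_2\lesssim\rho_{i_0}^{-p_{i_0}/2}$ for any fixed $i_0\in G_0$. Also $\|h_i\|_{2q}^q\lesssim\rho_i^{q-p_i/2}$. The Cauchy--Schwarz inequality now gives \eqref{Z}.

In both cases we add to $E$, for every choice of the data, the set where
\[
Z>\prod_{i\in A\cup\{j\}}\rho_i\ \prod_{i=1}^n\rho_i^{-\eps}.
\]
By \eqref{Z} it has measure $O(\prod_i\rho_i^{\eps q/n-p_i})$. For given levels there are $O(\prod_i\rho_i^{-r_i})$ choices of the other data. By the choice of $q$ we still have $|E|\lesssim1$.

\medskip\noindent\textbf{Step 2: square functions.}
Fix $x\notin E$ and $s\in L$. Put
\[
\xi_j=2^{M_j}s_j,\qquad\kappa_j(l)=S_j(s_j,2^{l+b}),\qquad\sigma_j(l)=\sup_{\psi\in\Psi_{l+M_j}}|\psi(D-\xi_j)f_j(x)| .
\]
The sequence $\kappa_j(l)$ is nondecreasing, is at most $1$ by \eqref{count}, and tends to $0$ as $l\to-\infty$. If $\kappa_j(l)=0$, then every term below that involves $f_j$ at the index $l$ vanishes.

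For a level $\rho$, the indices $l\le l_1$ with $\rho/2<\kappa_j(l)\le\rho$ form a finite interval. By Lemma \ref{model}(ii) and (iii), the $\ell^2$ norm of $\sigma_j$ on this interval is $O(H_\beta(x))=O(\rho^{1-\eps})$. Summing over the levels $\rho<2\kappa_j(l_1)$, we obtain
\begin{equation}\label{square}
\Big(\sum_{l\le l_1}\sigma_j(l)^2\Big)^{1/2}\lesssim\kappa_j(l_1)^{1-\eps}.
\end{equation}

\medskip\noindent\textbf{Step 3: paraproducts.}
We claim that for every $j$,
\begin{equation}\label{para}
\Big|\sum_{l=l_0}^{l_1}\psi^s_{j,l}(D-\xi_j)f_j(x)\prod_{i\ne j}\phi\big(2^{-l-M_i}(D-\xi_i)\big)f_i(x)\Big|\lesssim\prod_{i=1}^n\kappa_i(l_1)^{1-2\eps}.
\end{equation}
By monotonicity, $[l_0,l_1]$ splits into intervals on each of which $\rho_i/2<\kappa_i(l)\le\rho_i$ for all $i$, with fixed levels $\rho_i<2\kappa_i(l_1)$. Each tuple of levels occurs at most once. So we may assume that $[l_0,l_1]$ is one such interval, and it suffices to prove the bound $\prod_i\rho_i^{1-2\eps}$.

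Apply Lemma \ref{model}(iii) to each $f_i$ and $\xi_i$ on the scales $[l_0+M_i,l_1+M_i]$. We obtain functions $h_i,H_i$, intervals $J_i\ni x$ and unimodular constants $c_i$. Since $x\notin E$, we have $H_i(x)\le\rho_i^{1-\eps}$.

In case (a) put $s'=0$. In case (b) put $J=\bigcap_{i\in G_0}J_i$ and $s'=s(J)$. Then $2^{l_0+M}|J|\ge1$, and $|s-s'|\lesssim2^{l_0}$ because $G_0$ is a $\delta$-basis. In both cases \eqref{imitate} gives
\[
\psi^s_{j,l}(D-\xi_j)f_j(x)=c_j\psi^{s'}_{j,l}(D)h_j(x)+\eta_l,\qquad\sum_{l=l_0}^{l_1}|\eta_l|\lesssim H_j(x).
\]
In case (b) we have used here that replacing $s$ by $s'$ costs $O(2^{l_0-l}\M h_j(x))$.

For $i\ne j$ write
\[
\phi\big(2^{-l-M_i}(D-\xi_i)\big)f_i(x)=c_iP_{l+M_i}h_i(x)+y_{i,l}.
\]
The left side is $O(\rho_i)$ and the first term on the right is $O(\M h_i(x))$, so $|y_{i,l}|\lesssim H_i(x)$. The symbol of $\Delta_t$ is a fixed multiple of an element of $\Psi_t$. Hence \eqref{imitate} shows that the total variation of $y_{i,l}$ on $[l_0,l_1]$ is also $O(H_i(x))$.

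The terms $\eta_l$ contribute $O(\prod_iH_i(x))$ to \eqref{para}. Up to unimodular constants, the rest is a sum over sets $A\not\ni j$ of the expressions
\[
\sum_{l=l_0}^{l_1}Y_l^{s'}(x)\prod_{i\notin A\cup\{j\}}y_{i,l}.
\]
By summation by parts, each of them is $O(Z(x)\prod_{i\notin A\cup\{j\}}H_i(x))$. As $x\notin E$, this is $O(\prod_i\rho_i^{1-2\eps})$. This proves \eqref{para}.

\medskip\noindent\textbf{Step 4: conclusion.}
Let $\Sigma_l=\sum_{|z-s|\le R'2^l}m_{l,z}$. This symbol is supported in $\{|\zeta-s|\le3R2^l\}$. It agrees with $m_l$ on $\{|\zeta-s|\le(R-1)2^l\}$, and so by \eqref{axis} it agrees with $m_l$ on each line $s+\R e_j$.

Let $\pi_i$ be the operation that sets $\zeta_i=s_i$ in a symbol and then multiplies by $\phi(2^{-l}(\zeta_i-s_i))$. These operations commute, and
\[
\Sigma_l=\sum_{A\subset\{1,\dots,n\}}\ \prod_{i\in A}(1-\pi_i)\prod_{i\notin A}\pi_i\ \Sigma_l .
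\]
Since $\Sigma_l(s)=0$, the term $A=\emptyset$ vanishes, and the term $A=\{j\}$ equals
\[
m_l\big(s+(\zeta_j-s_j)e_j\big)\prod_{i\ne j}\phi\big(2^{-l}(\zeta_i-s_i)\big).
\]
The contribution of this term to \eqref{chain-est} is the sum in \eqref{para}.

Now let $|A|\ge2$, and insert the expansion \eqref{tensor} of $\Sigma_l$ about $s$. We obtain a summable combination of products $\prod_i\varphi_i(\zeta_i-s_i)$. Here each $\varphi_i$ is a bump adapted to $[-6R2^l,6R2^l]$, and $\varphi_i(0)=0$ for $i\in A$. Every factor contributes $O(\kappa_i(l_1))$. For $i\in A$ we can do better by splitting
\[
\varphi_i=\varphi_i\cdot\big(1-\phi(2^{-l}\cdot)\big)+\sum_{l'\le l}\varphi_i\cdot\big(\phi(2^{-l'}\cdot)-\phi(2^{1-l'}\cdot)\big).
\]
The first piece is $O(1)$ times an element of $\Psi_l$. Since $\varphi_i(0)=0$, the piece with index $l'$ is $O(2^{l'-l})$ times an element of $\Psi_{l'}$. So this factor contributes $O(\sum_{l'\le l}2^{l'-l}\sigma_i(l'))$. By \eqref{square}, the $\ell^2$ norm of this bound over $l\le l_1$ is $O(\kappa_i(l_1)^{1-\eps})$.

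We use the last bound for two indices in $A$, and sum in $l$ by the Cauchy--Schwarz inequality. The result is $O(\prod_i\kappa_i(l_1)^{1-\eps})$. Since $2\eps=\delta/2$, this proves \eqref{chain-est}.
\end{proof}

\section{The case of many frequencies}\label{many-sec}

We now prove Proposition \ref{pointwise}, with the set $E$ of Proposition \ref{chain}. Fix $x\notin E$. What remains is a counting argument at this one point.

\begin{lemma}\label{net}
There are finite sets $\N_0\subset\N_1\subset\dots\subset L$ with
\[
\#\N_\nu\lesssim(\nu+1)^n2^{\nu(1-\delta)}
\]
and the following property. If $\tau>0$, $\dist(\zeta,L)\le\tau$ and $S(\zeta,\tau)>2^{-\nu}$, then $\dist(\zeta,\N_\nu)\le C_1\tau$.
\end{lemma}

\begin{proof}
Let $\rho$ be a level. By \eqref{count}, at most $\rho^{-r_j}$ pairwise disjoint intervals $[y-\tau,y+\tau]$ can have $S_j(y,\tau)>\rho$. Hence there is a set $\Xi_j(\rho)$ of at most $\rho^{-r_j}$ points that meets every interval with this property. For finitely many intervals one chooses right endpoints greedily, and the general case follows by compactness.

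Let $\N_\nu$ consist of all $s\in L$ for which there are a $\delta$-basis $G$ and levels $\rho_j$, $j\in G$, such that
\[
s_j\in\Xi_j(\rho_j)\ \text{ for all }j\in G,\qquad\prod_{j\in G}(2\rho_j)^{r_j}\ge2^{-\nu(1-\delta)} .
\]
There are $O((\nu+1)^n)$ choices of $G$ and the levels. A point of $L$ is determined by its coordinates in $G$, so the bound on $\#\N_\nu$ follows.

Now let $\zeta$ and $\tau$ be as in the statement, and put $\kappa_j=S_j(\zeta_j,\tau)\in(0,1]$. For the random basis of Definition \ref{adm-def}, the inequality \eqref{theta} gives
\[
\mathbb E\log\prod_{j\in G}\kappa_j^{r_j}=\sum_jr_j\,\mathbb P(j\in G)\log\kappa_j\ge(1-\delta)\log S(\zeta,\tau).
\]
So some $\delta$-basis $G$ satisfies $\prod_{j\in G}\kappa_j^{r_j}\ge2^{-\nu(1-\delta)}$. Choose levels with $\rho_j<\kappa_j\le2\rho_j$. We obtain a point $s\in\N_\nu$ with $|s_j-\zeta_j|\le\tau$ for $j\in G$. If $\zeta'\in L$ and $|\zeta-\zeta'|\le\tau$, then $|s-\zeta'|\le2\tau/\delta$. Hence $|s-\zeta|\le C_1\tau$.
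\end{proof}

Enumerate the points of $\N_0$, then those of $\N_1\setminus\N_0$, and so on, as $s^1,s^2,\dots$. Let $\nu(i)$ be the least $\nu$ with $s^i\in\N_\nu$. Then $\log i\lesssim\nu(i)+1$. Put
\[
R_i=R\,(1+1/i),\qquad d_i=\min_{i'<i}|s^i-s^{i'}|,\qquad d_1=\infty .
\]

Fix $l_0\le l_1\le l_*$, and consider the pairs $(l,z)$ with $l_0\le l\le l_1$ and $T_{m_{l,z}}(x)\ne0$. There are finitely many, since the $\widehat f_j$ have compact support. By \eqref{cube} and Lemma \ref{net}, each such $z$ lies within $R2^l$ of some $s^i$. We assign $(l,z)$ to the least $i$ for which $|z-s^i|\le R_i2^l$.

Fix $i$, and write $\nu=\nu(i)$. We estimate the total contribution of the pairs assigned to $i$, distinguishing three ranges of $l$. Let $C_2=\max(4R,C_12^b)$.

\medskip\noindent\textbf{Case 1: $d_i>C_22^l$.}
No $z$ with $|z-s^i|\le R_i2^l$ can be assigned to an earlier index. These $l$ form an initial segment $[l_0,l']$ of $[l_0,l_1]$, so their contribution is a sum of the form \eqref{chain-est}. If $\nu\ge1$, then $\dist(s^i,\N_{\nu-1})\ge d_i>C_12^{l'+b}$, and Lemma \ref{net} gives $S(s^i,2^{l'+b})\le2^{1-\nu}$. For $\nu=0$ this bound is trivial. By Proposition \ref{chain}, the contribution is $O(2^{-\nu(1-\delta/2)})$.

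\medskip\noindent\textbf{Case 2: $d_i\le R2^l/i^2$.}
For $i'<i$ we have $R_{i'}-R_i\ge R/i^2$. So every $z$ with $|z-s^i|\le R_i2^l$ satisfies $|z-s^{i'}|\le R_{i'}2^l$ for some $i'<i$. No pair with this $l$ is assigned to $i$.

\medskip\noindent\textbf{Case 3: the remaining $l$.}
There are $O(1+\log i)=O(\nu+1)$ such $l$, and for each of them $O(1)$ pairs are assigned to $i$. If $\nu\ge1$, these pairs have $\dist(z,\N_{\nu-1})>R2^l=C_12^{l+3}$. By Lemma \ref{net} and \eqref{cube}, each contributes $O(2^{-\nu})$. For $\nu=0$ this bound is again trivial.

\medskip
Thus the index $i$ contributes $O(2^{-\nu(1-\delta/2)})$ in all. Summing over $i$, we obtain
\[
\Big|\sum_{l=l_0}^{l_1}T_{m_l}(x)\Big|\lesssim\sum_{\nu\ge0}(\nu+1)^n\,2^{\nu(1-\delta)}\,2^{-\nu(1-\delta/2)}\lesssim1 .
\]
This proves Proposition \ref{pointwise}, and with it Theorem \ref{main}.\qed

\section{Proof of Corollaries \ref{kernel-cor} and \ref{form-cor}}\label{cor-sec}

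Write $\gamma_j=\min(1/2,1/p_j')$.

\begin{proof}[Proof of Corollary \ref{kernel-cor}]
Put $\lambda_j=1/|v_j|$ and $U\zeta=\sum_j\zeta_jv_j/|v_j|$. Let $L$ be the kernel of $U$, which has dimension $k=n-d$. By Cramer's rule, every set of $k$ indices is a $\delta$-basis for some $\delta$ depending only on $n$ and $\delta_0$. Likewise $|U\zeta|$ is comparable to $\dist(\zeta,L)$. So $m=\widehat K\circ U$ is a bounded multiple of an invariant symbol singular along $L$, and $T=T_m$.

The hypothesis on the exponents says that $\sum_j\gamma_j>k$. The numbers $\theta_j=k\gamma_j/\sum_i\gamma_i$ satisfy $0\le\theta_j<\gamma_j$ and sum to $k$. Hence the vector $(\theta_j)$ is a convex combination of indicators of $k$-element sets. After decreasing $\delta$, the subspace $L$ is $\delta$-admissible, and Theorem \ref{main}(a) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{form-cor}]
Write $\Gamma'=\{(x_j\cdot y)_j:y\in\R^k\}$. By nondegeneracy, any $k$ of the vectors $x_j\in\R^k$ are independent. The theorem of Barthe \cite{barthe} and Forster \cite{forster} provides an invertible matrix $Q$ such that the unit vectors $u_j=Qx_j/|Qx_j|$ satisfy $\sum_ju_j\otimes u_j=\frac nkI$. With $\lambda_j=|Qx_j|$ we get $L=\{(u_j\cdot y)_j:y\in\R^k\}$, and this subspace is balanced.

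We claim that all balanced subspaces of dimension $k$, degenerate or not, are $\delta$-admissible for a single $\delta$ depending only on $n$ and the $p_j$. Let $L$ be balanced. For a set $A$ of indices, let $L_A$ be the space of $\zeta\in L$ that vanish on $A$, and let $c(A)=\dim L_A$. The orthogonal projection onto $L_A$ has diagonal entries equal to $0$ on $A$ and at most $k/n<1/2$ elsewhere. Its trace is $c(A)$. So if $c(A)\ge1$, at least $2c(A)+1$ indices lie outside $A$.

Since $\sum_j1/p_j=1$, at most one $\gamma_j$ is less than $1/2$. Hence the numbers $\theta_j=\gamma_j-\frac1n\min_i\gamma_i\in[0,1]$ satisfy
\[
\sum_{j\notin A}\theta_j\ge c(A)\qquad\text{for all }A .
\]
Consider the matroid of the coordinate functionals on $L$, in which $A$ has rank $k-c(A)$. By Edmonds' theorem \cite[Section 40.2]{schrijver}, these inequalities say that $(\theta_j)$ is a convex combination of indicators of spanning sets. It therefore dominates a convex combination of indicators of bases.

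For $\delta$ small enough, these finitely many bases are $\delta$-bases for all subspaces in a neighborhood of $L$. All those subspaces are then $\delta$-admissible. The balanced subspaces form a compact subset of the Grassmannian, and the claim follows.

If $k\ge2$, hypothesis (a) of Theorem \ref{main} holds by assumption. If $k=1$, then $L$ is spanned by a vector with entries $\pm1$, so every singleton is a $\delta$-basis and (b) holds. The theorem gives $\|T_m\|_1\le C\prod_j\|f_j\|_{p_j}$. The form in \eqref{form-est} equals $\int T_m$, which completes the proof.
\end{proof}

\section{Proof of Proposition \ref{counter}}\label{counter-sec}

Fix a nondegenerate balanced subspace $L$ of dimension $k$; one exists by the first paragraph of the preceding proof. No nonzero vector of $L$ is supported on two coordinates, since $n-2\ge k$. We can therefore choose $\lambda^0,\lambda'\in L^\perp$ with $\lambda^0_1=1$, $\lambda'_1=0$ and $\lambda'_j\ne0$ for $j\ge2$. For large $\tau$ put
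\[
\lambda=\lambda^0+\tau\lambda',\qquad\Gamma'=\{(\lambda_j\zeta_j)_j:\zeta\in L\}.
\]
Then $\Gamma'$ is a nondegenerate subspace of $\Gamma$, and $\lambda$ is a choice of dilations as in Corollary \ref{form-cor}. Since $k\ge2$, there is a unit vector $z\in L$ with $z_1=0$.

Let $\pi$ be the orthogonal projection onto $L^\perp$. Let $\Phi$ be a smooth function that equals $1$ on $[\frac12,2]$ and is supported in $[\frac14,4]$. For a large integer $K$ put
\[
m(\zeta)=\sum_{l=1}^K\Phi\Big(\frac{|\pi\zeta|}{100^l|\pi e_1|}\Big)\,e^{2\pi i\,100^{-l}\zeta\cdot z}.
\]
Up to a constant independent of $K$, this is a symbol singular along $L$. It satisfies
\[
m(\xi e_1+yz)=e^{2\pi i\,100^{-l}y}\qquad\text{if }|\xi-100^l|\le1\text{ and }1\le l\le K .
\]

Let $\chi\ge0$ be a Schwartz function with $\chi\ge1$ on $[0,1]$ and Fourier support in $[-1,1]$. Put
\[
f_1(x)=\chi(x)\sum_{l=1}^Ke^{2\pi i\,100^lx}.
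\]
By lacunarity $\|f_1\|_{p_1}\lesssim K^{1/2}$.

Divide $[0,1]$ into intervals $I$ of length $100^{-K-1}$, with centers $x_I$. For each $I$ there is a real number $y_I$ such that $100^{-l}y_I+100^lx_I$ lies within $1/20$ of an integer for all $1\le l\le K$. Indeed, the $l$-th condition defines a union of intervals of length $100^l/10$ with period $100^l$, and we can choose nested intervals for $l=K,K-1,\dots,1$. Take smooth functions $0\le\chi_I\le1_I$ that equal $1$ on the middle half of $I$, and put
\[
f_j(x)=\sum_Ie^{2\pi i\lambda_jz_jy_Ix}\chi_I(x)\qquad(j\ge2).
\]
These functions have norm at most $1$ in every $L^p$.

Expand the form in \eqref{form-est} as a finite sum over tuples $(I_2,\dots,I_n)$. In each term substitute $\xi_j=\lambda_jz_jy_{I_j}+\eta_j$ for $j\ge2$. The $j$-th argument of $m$ becomes $z_jy_{I_j}+\eta_j/\lambda_j$. Since $m$ is Lipschitz and the $\widehat\chi_I$ decay rapidly, dropping the $\eta_j/\lambda_j$ causes an error that tends to $0$ as $\tau\to\infty$.

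After this change the symbol acts on $f_1$ alone. So the term is an integral in $x$ containing the factor $\prod_{j\ge2}\chi_{I_j}(x)$, and it vanishes unless all the $I_j$ are equal. If they are equal, the modulations cancel, because $\lambda\cdot z=0$ and $z_1=0$. Hence as $\tau\to\infty$ the form tends to
\[
\sum_I\int\chi(x)\chi_I(x)^{n-1}\sum_{l=1}^Ke^{2\pi i(100^{-l}y_I+100^lx)}\,dx .
\]
On $I$ each exponential has real part at least $1/2$, so this limit has real part at least $K/4$. A constant in \eqref{form-est} valid for all $\tau$ must therefore be $\gtrsim K^{1/2}$. As $K$ is arbitrary, there is no such constant.\qed

\begin{thebibliography}{99}

\bibitem{barthe} F. Barthe, \emph{On a reverse form of the Brascamp--Lieb inequality}, Invent. Math. 134 (1998), 335--361.

\bibitem{carleson} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. 116 (1966), 135--157.

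\bibitem{cghs} M. Christ, L. Grafakos, P. Honz\'ik and A. Seeger, \emph{Maximal functions associated with Fourier multipliers of Mikhlin--H\"ormander type}, Math. Z. 249 (2005), 223--240.

\bibitem{cm} R. Coifman and Y. Meyer, \emph{Au del\`a des op\'erateurs pseudo-diff\'erentiels}, Ast\'erisque 57 (1978).

\bibitem{dmt} Y. Do, C. Muscalu and C. Thiele, \emph{Variational estimates for the bilinear iterated Fourier integral}, J. Funct. Anal. 272 (2017), 2176--2233.

\bibitem{forster} J. Forster, \emph{A linear lower bound on the unbounded error probabilistic communication complexity}, J. Comput. System Sci. 65 (2002), 612--625.

\bibitem{fst} M. Fraccaroli, O. Saari and C. Thiele, \emph{Uniform bounds for bilinear symbols with linear $K$-quasiconformally embedded singularity}, arXiv:2402.11661.

\bibitem{gk} L. Grafakos and N. Kalton, \emph{Some remarks on multilinear maps and interpolation}, Math. Ann. 319 (2001), 151--180.

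\bibitem{gl} L. Grafakos and X. Li, \emph{Uniform bounds for the bilinear Hilbert transforms, I}, Ann. of Math. 159 (2004), 889--933.

\bibitem{janson} S. Janson, \emph{On interpolation of multi-linear operators}, in Function Spaces and Applications (Lund, 1986), Lecture Notes in Math. 1302, Springer, 1988, 290--302.

\bibitem{lt} M. Lacey and C. Thiele, \emph{On Calder\'on's conjecture}, Ann. of Math. 149 (1999), 475--496.

\bibitem{li} X. Li, \emph{Uniform bounds for the bilinear Hilbert transforms, II}, Rev. Mat. Iberoam. 22 (2006), 1069--1126.

\bibitem{mtt-1} C. Muscalu, T. Tao and C. Thiele, \emph{Multi-linear operators given by singular multipliers}, J. Amer. Math. Soc. 15 (2002), 469--496.

\bibitem{mtt-2} C. Muscalu, T. Tao and C. Thiele, \emph{Uniform estimates on paraproducts}, J. Anal. Math. 87 (2002), 369--384.

\bibitem{mtt-3} C. Muscalu, T. Tao and C. Thiele, \emph{Uniform estimates on multi-linear operators with modulation symmetry}, J. Anal. Math. 88 (2002), 255--309.

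\bibitem{osttw} R. Oberlin, A. Seeger, T. Tao, C. Thiele and J. Wright, \emph{A variation norm Carleson theorem}, J. Eur. Math. Soc. 14 (2012), 421--464.

\bibitem{openai} OpenAI, \emph{An $L^3$ bound for the trilinear Hilbert transform}, preprint, 2026, github.com/openai/math.

\bibitem{schrijver} A. Schrijver, \emph{Combinatorial Optimization: Polyhedra and Efficiency}, Springer, 2003.

\bibitem{stein} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{thiele} C. Thiele, \emph{A uniform estimate}, Ann. of Math. 156 (2002), 519--563.

\bibitem{uw} G. Uraltsev and M. Warchalski, \emph{The full range of uniform bounds for the bilinear Hilbert transform}, arXiv:2205.09851.

\bibitem{young} L. C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. 67 (1936), 251--282.

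\end{thebibliography}

\end{document}
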